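\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs,url}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakc}{\mathfrak c}
\newcommand{\frakn}{\mathfrak n}
\newcommand{\frakq}{\mathfrak q}
\newcommand{\frakr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
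\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Analytic ranks of newforms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11G40, 11N37, 11F72}

\begin{abstract}
We prove that there is an absolute constant $\delta_0>0$ such that, for every
large integer $N$, at least $1/4+\delta_0$ of the newforms of weight $2$ and
level $N$ have analytic rank zero and at least $7/16+\delta_0$ have analytic
rank one. There is no condition on the factorization of $N$. In particular, the
Mordell--Weil rank of $J_0(N)$ exceeds $7/16$ of its dimension for all large
$N$. The proof uses the zero-free half-plane for Dirichlet $L$-functions.
Without it we obtain the proportions $1/4-o(1)$ and $7/16-o(1)$, again for all
levels.
\end{abstract}

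\maketitle

\section{Introduction}

Let $\calH(N)$ be the set of normalized newforms of weight $2$ for
$\Gamma_0(N)$, and write $r(f)$ for the order of vanishing of $L(s,f)$ at the
central point. It was conjectured by Brumer \cite{Br} and Murty \cite{Mu} that,
as $N\to\infty$, half of these forms have $r(f)=0$ and half have $r(f)=1$.
By the work of Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL}, forms
of the first kind give quotients of $J_0(N)$ with finite Mordell--Weil group,
and forms of the second kind give independent rational points on $J_0(N)$.

Following Duke \cite{Du}, positive proportions were obtained for prime level by
VanderKam \cite{Va} and by Kowalski and Michel \cite{KM1}, \cite{KM2}. The best
constants that we know of in the literature are $1/4$ for rank zero, due to
Iwaniec and Sarnak \cite{IS}, and $7/16$ for rank one, due to Kowalski, Michel
and VanderKam \cite{KMV1}. Both come from a mollifier of length $N^{1/2-\eps}$.
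This length is a well known barrier. Iwaniec and Sarnak showed that a proportion
greater than $1/4$ of central values that are not too small would exclude
Landau--Siegel zeros; see \cite{BPZ} for results in the presence of such zeros.
Moreover, all of these theorems restrict the factorization of $N$, see
Table~\ref{tab:survey}.

In this paper we do two things. We remove every restriction on the level, and we
go beyond both constants.

\begin{table}[h]
\centering
\caption{\label{tab:survey} Asymptotic lower bounds for the proportion of
newforms of given analytic rank (in some sources with harmonic weights).}
\begin{tabular}{llcc}
\toprule
 & level & $r(f)=0$ & $r(f)=1$\\ \midrule
\cite{KM1}, \cite{KM2} & prime & $1/6$ & $19/54$\\
\cite{IS} & squarefree, $\varphi(N)\sim N$ & $1/4$ & \\
\cite{KMV1} & prime & $1/4$ & $7/16$\\
\cite{BF} & prime power & $1/4$ & \\
\cite{ILS}, assuming GRH & squarefree & $9/32$ & $15/32$\\
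Theorem \ref{thm:main} & arbitrary & $1/4+\delta_0$ & $7/16+\delta_0$\\
\bottomrule
\end{tabular}
\end{table}

More precisely, we prove the following (see Theorem~\ref{thm:main} and
Corollary~\ref{cor:jac}).

\begin{theorem*}
There is a $\delta_0>0$ such that, for every sufficiently large integer $N$,
\begin{align*}
|\{f\in\calH(N);\ r(f)=0\}|&\geq(\tfrac14+\delta_0)\,|\calH(N)|,\\
|\{f\in\calH(N);\ r(f)=1\}|&\geq(\tfrac7{16}+\delta_0)\,|\calH(N)|,
\end{align*}
and $\rank J_0(N)(\Q)\geq(\frac7{16}+\frac{\delta_0}2)\dim J_0(N)$.
\end{theorem*}

The constant $\delta_0$ is very small, and we do not compute it. Its positivity
rests on the recent theorem that Dirichlet $L$-functions have a common zero-free
half-plane $\Re s>7/8$, which we quote from the preprints \cite{OA1},
\cite{OA2}. The bounds $1/4-o(1)$ and $7/16-o(1)$ for arbitrary level do not
depend on that theorem, see Remark~\ref{rem:without}.

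We now describe the proof. Newforms are isolated by inclusion and exclusion over
the levels $N/D$. Formulas of this kind appear in \cite{ILS}, \cite{Ro},
\cite{BBDDM} and \cite{PY}. In Section~\ref{sect:new} we derive one in which one
of the two indices is unrestricted. It lets us keep the Euler factors at the
primes dividing $N$, and mollify those at small primes. The terms with large $D$
are negligible, because oldforms have smaller conductor. The root number, which
is not a Hecke eigenvalue for general $N$, never has to be detected.

When the mollifier is longer than $N^{1/2}$, the other terms lead to sums of the
shape $\sum\mu(m_1)\mu(m_2)\tau(m_1m_2-t)$, with $t$ as large as $m_1m_2$, in
which we have to save a power of $N$. They are related to the Titchmarsh divisor
problem, where Drappeau \cite{Dr} and Assing, Blomer and Li \cite{ABL} obtained
power savings under GRH. We weight the long terms of the mollifier by the number
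of their prime factors in a suitable range, somewhat as in \cite{Fe}. By the
Tur\'an--Kubilius inequality this hardly changes the main terms. It also
provides a short bilinear variable, after which Linnik's dispersion method
\cite{Li} needs nothing deeper than Weil's bound. This use of a small prime
factor goes back to K\'atai \cite{Ka}; see \cite{FR} for its use in dispersion
estimates and \cite{Pi} for the reduction to a shifted convolution sum. The
zero-free half-plane takes care of the small moduli. The divisor sums are
treated in Section~\ref{sect:div} and the moments in Section~\ref{sect:mom}.
The theorem and its applications follow in Section~\ref{sect:rank}.

Throughout, $\tau$ is the divisor function, $S(m,n;c)$ is the Kloosterman sum,
and $\frakr_c(n)=S(n,0;c)$ is the Ramanujan sum, so that
$|\frakr_c(n)|\leq(c,n)$. We put $\calL=\log N$. A superscript $(q)$ on an Euler
product means that the primes dividing $q$ are omitted.

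\section{Newforms and oldforms}
\label{sect:new}

Let $f=\sum\lambda_f(n)\sqrt n\,e^{2\pi inz}$ be a newform of weight $2$ and
level $N_f$. The function $\lambda_f$ is real and multiplicative, and
$|\lambda_f|\leq\tau$. For $p\mid N_f$ we have
$\lambda_f(pn)=\lambda_f(p)\lambda_f(n)$, where $\lambda_f(p)=\pm p^{-1/2}$ if
$p\,\|\,N_f$ and $\lambda_f(p)=0$ otherwise. For $f\in\calH(N)$ we put
$Q=\sqrt N/2\pi$ and
\[
\Lambda(s)=Q^s\,\Gamma(1+s)L(\tfrac12+s,f),\qquad
L(s,f)=\sum_n\lambda_f(n)n^{-s}=\prod_pL_p(s).
\]
The function $\Lambda$ is entire, and it is even or odd. Hence, for
$j\in\{0,1\}$, we have $r(f)=j$ if and only if $\Lambda^{(j)}(0)\neq0$.

If $\sum a_\phi(n)\sqrt n\,e^{2\pi inz}$ runs through an orthonormal basis of
$S_2(\Gamma_0(M))$, Petersson's formula reads
\begin{equation}\label{eq:pet}
\Delta_M(m,n):=\frac1{4\pi}\sum_\phi\overline{a_\phi(m)}a_\phi(n)
=\one_{m=n}-2\pi\sum_{M\mid c}\frac{S(m,n;c)}c
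J_1\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{equation}
For $N_f\mid M$ we define a multiplicative function $\lambda_{f,M}$ by setting,
for $i\geq1$,
\[
\lambda_{f,M}(p^i)=\begin{cases}
0,&\text{if }p^2\mid M,\\
\lambda_f(p^i)-\frac p{p+1}\lambda_f(p)\lambda_f(p^{i-1}),
 &\text{if }p\,\|\,M\text{ and }p\nmid N_f,\\
\lambda_f(p^i),&\text{otherwise.}
\end{cases}
\]
With $\iota(M)=M\prod_{p\mid M}(1+1/p)$ we put
\[
\omega_f(M)=12\Big(\iota(M)\Res_{s=1}\sum_n\lambda_{f,M}(n)^2n^{-s}\Big)^{-1}.
\]

\begin{lemma}\label{lem:iso}
\textup{(i)} If $(m,M)=1$, then for every $n$ we have
\[
\Delta_M(m,n)=\sum_{f:\,N_f\mid M}\omega_f(M)\lambda_f(m)\lambda_{f,M}(n).
\]
\textup{(ii)} The sum $\sum_{i\geq0}\lambda_{f,M}(p^i)^2p^{-i}$ equals
$(1-p^{-1})^{-1}\sum_i\lambda_f(p^{2i})p^{-i}$ if $p\nmid M$. It equals
$(1-p^{-2})^{-1}$ if $p\,\|\,M$, and $1$ if $p^2\mid M$.
\end{lemma}

\begin{proof}
Let $p\nmid N_f$. Write $\lambda=\lambda_f(p)$ and
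$T_k=\sum_i\lambda_f(p^{i+k})\lambda_f(p^i)p^{-i}$. The Hecke recursion gives
$T_1+T_1/p=\lambda T_0$, and the Rankin--Selberg factor at $p$ is
\[
T_0=(1-p^{-1})^{-1}\sum_i\lambda_f(p^{2i})p^{-i}
=(1-p^{-2})^{-1}\Big(1-\frac{p\lambda^2}{(p+1)^2}\Big)^{-1}.
\]
If moreover $p\,\|\,M$, it follows that
\begin{equation}\label{eq:orth}
\sum_{i\geq1}\frac{\lambda_{f,M}(p^i)\lambda_f(p^{i-1})}{p^i}=0,\qquad
\sum_{i\geq0}\frac{\lambda_{f,M}(p^i)^2}{p^i}
=T_0\Big(1-\frac{p\lambda^2}{(p+1)^2}\Big).
\end{equation}
This proves (ii), the other cases being immediate.

The Dirichlet series of $\lambda_{f,M}$ is $L(s,f)$ times a product of
polynomials in $p^{-s}$ of degree at most $\operatorname{ord}_p(M/N_f)$. Hence
$f_M=\sum\lambda_{f,M}(n)\sqrt n\,e^{2\pi inz}$ lies in the span of the $f(dz)$
with $d\mid M/N_f$. By the Rankin--Selberg method, the inner product of two
forms of level $M$ with normalized coefficients $a(n)$ and $b(n)$ is
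$\frac{\iota(M)}{48\pi}\Res_{s=1}\sum a(n)\overline{b(n)}n^{-s}$. For $f_M$ and
$f(dz)$ with $d>1$, the Euler factor at a prime $p\mid d$ vanishes at $s=1$.
This is trivial if $p^2\mid M$, and is \eqref{eq:orth} otherwise. So we can
complete $f_M/\|f_M\|$ to an orthonormal basis of the span by forms whose $m$-th
coefficient is zero. Since $4\pi\|f_M\|^2=\omega_f(M)^{-1}$, we obtain (i).
\end{proof}

In particular $\omega_f(M)\ll M^\eps(N_f/M)\,\omega_f(N_f)$. For $f\in\calH(N)$
we find
\begin{equation}\label{eq:omega}
\omega_f(N)=\frac{12}{N\calZ_f}\prod_{p^2\mid N}(1-p^{-2})^{-1},\qquad
\calZ_f=\frac{L^{(N)}(1,\operatorname{sym}^2f)}{\zeta^{(N)}(2)}.
\end{equation}
We define the harmonic average of a function $F$ on $\calH(N)$ by
\[
\E^h[F]=\frac1{\frakc_N}\sum_{f\in\calH(N)}\omega_f(N)F(f),\qquad
\frakc_N=\prod_{p^2\|N}\Big(1-\frac p{p^2-1}\Big)
\prod_{\substack{p\mid N\\ \operatorname{ord}_pN\neq2}}\Big(1-\frac1p\Big)
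\asymp\frac{\varphi(N)}N.
\]
We compare it with the expectation $\E$ in the following model. The $\lambda(p)$
are independent. They have the Sato--Tate distribution if $p\nmid N$, take the
values $\pm p^{-1/2}$ with equal probability if $p\,\|\,N$, and vanish if
$p^2\mid N$. The $\lambda(n)$, the Euler factors $L_p$ and, for $\Re s>1/2$, the
function $\Lambda(s)$ are defined as for a newform of level $N$.

For a squarefree $D\mid N$ we let $D_1$ and $D_2$ be the products of the primes
$p\mid D$ with $p\,\|\,N$ and $p^2\,\|\,N$, respectively.

\begin{proposition}\label{prop:new}
If $(m,N)=1$, then for every $n$ the quantity
$\frakc_N\E^h[\lambda(m)\lambda(n)]$ is equal to
\begin{equation}\label{eq:new}
\sum_{D\mid N}\frac{\mu(D)}D\prod_{p\mid D_2}(1-p^{-2})^{-1}
\sum_{\ell\mid D_1^\infty}\frac1\ell
\sum_{\substack{v_1\mid D_1,\ v_2\mid D_2\\ v_1v_2\mid n}}\mu(v_1v_2)\,
\Delta_{N/D}\Big(m\ell^2v_1,\frac n{v_1}\Big).
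\end{equation}
The diagonal terms of \eqref{eq:pet} contribute exactly
$\frakc_N\E[\lambda(m)\lambda(n)]$ to this sum.
\end{proposition}

\begin{proof}
By M\"obius inversion, the quantity equals
\[
\sum_{D\mid N}\mu(D)\sum_{f:\,N_f\mid N/D}
\omega_f(N)\lambda_f(m)\lambda_{f,N}(n).
\]
For $N_f\mid N/D$, Lemma \ref{lem:iso} (ii) and the definition of
$\lambda_{f,N}$ give
\begin{align*}
\omega_f(N)&=\frac{\omega_f(N/D)}D\prod_{p\mid D_2}(1-p^{-2})^{-1}
\sum_{\ell\mid D_1^\infty}\frac{\lambda_f(\ell^2)}\ell,\\
\lambda_{f,N}(n)&=\sum_{v_2\mid(D_2,n)}\mu(v_2)\sum_{v_1\mid(D_1,n)}\mu(v_1)
\lambda_{f,N/D}\Big(\frac n{v_1}\Big)\prod_{p\mid v_1}\frac{p\lambda_f(p)}{p+1}.
\end{align*}
Now \eqref{eq:new} follows from Lemma \ref{lem:iso} (i) and the identity
\[
\frac{p\lambda_f(p)}{p+1}\sum_i\lambda_f(p^{2i})p^{-i}
=\sum_i\lambda_f(p^{2i+1})p^{-i}\qquad(p\nmid N_f).
\]
A diagonal term has $n=m(\ell v_1)^2$ and $v_2=1$, and the sum of these terms
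factors over the primes dividing $N$. If $p\,\|\,N$ and $p^{2i}\,\|\,n$, the
factor is $1-p^{-1}$ for $i=0$, and
$-p^{-1}(p^{-i}-p^{1-i})=(1-p^{-1})p^{-i}$ for $i\geq1$. In both cases it equals
$(1-p^{-1})\E[\lambda(p^{2i})]$. If $p^2\mid N$, then $p\nmid n$ and the factor
is that of $\frakc_N$. When there is no diagonal term, the expectation vanishes
as well.
\end{proof}

Weil's bound shows that the sum over $c$ in \eqref{eq:pet} is
$O(n^{1/2}(mn)^{1/4+\eps}M^{\eps-1})$. Hence
\begin{equation}\label{eq:short}
\E^h[\lambda(m)\lambda(n)]=\one_{m=n}+O(mnN^{\eps-1})\qquad\text{if }(mn,N)=1.
\end{equation}

\subsection{Large sieve inequalities}
We use two consequences of the work of Deshouillers and Iwaniec. Let $(a_m)$ and
$(b_n)$ be supported on $m\leq x$ and $n\leq x'$. By \cite[Theorem 2]{DI},
\begin{equation}\label{eq:ls1}
\sum_{f\in\calH(M)}\omega_f(M)\Big|\sum_ma_m\lambda_f(m)\Big|^2
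\ll x^\eps\Big(1+\frac xM\Big)\|a\|_2^2.
\end{equation}
Let $\psi$ be a fixed smooth function with compact support in $(0,\infty)$, and
let $C\geq\sqrt{xx'}$. Then, by \cite[Proposition 5.1]{KMV2},
\begin{multline}\label{eq:ls2}
\sum_{m,n}a_mb_n\sum_{M\mid c}\psi\Big(\frac cC\Big)\frac{S(m,n;c)}c
J_1\Big(\frac{4\pi\sqrt{mn}}c\Big)\\
\ll C^\eps\Big(\frac{xx'}{C^2}\Big)^{1/4}\Big(1+\frac xM\Big)^{1/2}
\Big(1+\frac{x'}M\Big)^{1/2}\|a\|_2\|b\|_2.
\end{multline}

\begin{lemma}\label{lem:triv}
Let $M\mid N$ and $X\leq N$. Let $\calM=\sum x_m\lambda_f(m)m^{-1/2}$, where
$m\leq X$, $(m,N)=1$ and $x_m\ll N^\eps$. For $0\leq\Re s\leq1$ we have
\[
\sum_{f:\,N_f\mid M}\omega_f(M)\big(1+|L(\tfrac12+s,f)\calM|^2\big)
\ll N^\eps(1+|s|)^2(1+X/\sqrt M).
\]
\end{lemma}

\begin{proof}
Consider the forms with $N_f=M'$. By the approximate functional equation and the
Hecke relations, $L(\frac12+s,f)\calM$ is bounded, up to a negligible error, by
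two sums $|\sum c_n\lambda_f(n)n^{-1/2}|$ with $c_n\ll(nN)^\eps$, of length
$N^\eps(1+|s|)^{1+\eps}X\sqrt{M'}$. We apply \eqref{eq:ls1} at level $M'$,
multiply by $M^\eps M'/M$, and sum over $M'\mid M$.
\end{proof}

\subsection{Harmonic weights}
We remove the weights $\omega_f(N)$ by a variant of the method of \cite{KM1}.
For a fixed integer $P_0\geq5$ put
\[
\Phi=\prod_{p\leq P_0,\ p\nmid N}\ \sum_{0\leq i\leq P_0}\lambda(p^{2i})p^{-i}.
\]
The complete series are at least $2/3$ and their tails are smaller than $1/2$.
Hence $\Phi>0$. Clearly $\E[\Phi]=1$.

\begin{lemma}\label{lem:weights}
Uniformly for $\mathcal G\subset\calH(N)$, and with an absolute implied
constant,
\[
|\mathcal G|/|\calH(N)|\geq\E^h[\Phi\one_{\mathcal G}]-O(P_0^{-1/2})-o(1)
\qquad(N\to\infty).
\]
\end{lemma}

\begin{proof}
The dimension formula \cite[Theorem 1]{Ma} gives
$|\calH(N)|\sim\frac N{12}\frakc_N\prod_{p^2\mid N}(1-p^{-2})$. By
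\eqref{eq:omega}, the left hand side is therefore
$(1+o(1))\E^h[\calZ_f\one_{\mathcal G}]$.

There are $O(N^{1/2+\eps})$ forms with complex multiplication in $\calH(N)$. The
symmetric squares of the others are cuspidal, satisfy the Ramanujan conjecture,
have conductor $N^{O(1)}$, and have the same component at infinity. Each of them
arises from $O(N^\eps)$ forms, which are quadratic twists of one another. By the
density theorem \cite[Theorem 2]{KM3}, such a family of $L$-functions has
$O(T^{O(1)}N^{O(1-\alpha)})$ zeros with $\Re s\geq\alpha\geq3/4$ and
$|\Im s|\leq T$. We fix $\alpha<1$ close to $1$ and take $T=\calL^3$. Then,
outside a set of $O(N^{1/2+\eps})$ forms, $L(s,\operatorname{sym}^2f)$ is entire
and has no such zero. Since $\omega_f(N)\ll N^{\eps-1}$ by \cite{HL}, the
exceptional set has harmonic measure $o(1)$.

For the remaining forms, the Borel--Carath\'eodory and three circles theorems
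give $L(s,\operatorname{sym}^2f)\ll N^\eps$ for $\Re s\geq(1+\alpha)/2$ and
$|\Im s|\leq\calL^2$. A contour shift then shows that
\[
\calZ_f=\calZ_f'+o(1),\qquad
\calZ_f'=\sum_{(\ell,N)=1}\frac{\lambda_f(\ell^2)}\ell\exp(-\ell N^{-1/10}).
\]
Finally, \eqref{eq:short} gives
$\E^h[|\calZ_f'-\Phi|^2]\leq\sum_{\ell>P_0}\ell^{-2}+o(1)$. As $\calZ_f>0$ and
$\Phi$ is bounded, the lemma follows.
\end{proof}

\section{Shifted divisor sums}
\label{sect:div}

The following theorem is used only through its corollary.

\begin{theorem}[\cite{OA1}, \cite{OA2}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with $\Re s>11/12$.
\end{theorem}

The paper \cite{OA1} proves this with $7/8$ in place of $11/12$, and \cite{OA2}
gives another proof of the version stated here.

\begin{corollary}\label{cor:mob}
Uniformly in $x\geq1$, in positive integers $q$ and $\frakn$, and in $a\in\Z$,
\[
\sum_{\substack{m\leq x,\ (m,\frakn)=1\\ m\equiv a\ (q)}}\mu(m)
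\ll x^{11/12}(xq\frakn)^\eps.
\]
\end{corollary}

\begin{proof}
After dividing $m$ by $(a,q)$ and enlarging $\frakn$, we may assume that
$(a,q)=1$. Littlewood's argument deduces from Theorem \ref{thm:qrh} that
$1/L^{(\frakn)}(s,\chi)\ll(q\frakn(2+|s|))^\eps$ for $\Re s\geq11/12+\eps$ and
all $\chi$ modulo $q$. We apply Perron's formula and average over $\chi$.
\end{proof}

Let $Z\geq1$ and $x_1,\dots,x_d\gg1$. A smooth function on $\R_{>0}^d$ is called
\emph{$Z$-smooth of size $(x_1,\dots,x_d)$} if it is supported where the $i$-th
variable is $\asymp x_i$, and if its derivatives of order $k\geq0$ with respect
to the logarithms of the variables are $O_k(Z^k)$. Such a function has variation
$O(Z)$ in each variable. For $d=1$, Mellin inversion writes it as an integral of
the functions $x^{i\xi}$ of total mass $O(Z)$.

Let $W$ be $Z$-smooth of size $(H_1,H_2)$ and let $R\geq1$. For positive
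integers $n$ we put
\[
\tau_W(n)=\sum_{hk=n}W(h,k),\qquad
\tau_W^\sharp(n)=\sum_{e\leq R}\frakr_e(n)\sum_{e\mid h}\frac{W(h,n/h)}h,\qquad
\tau_W^\flat=\tau_W-\tau_W^\sharp.
\]
These functions are defined to be zero at all other real numbers. Since
$\frakr_e(n)=\sum_{d\mid(e,n)}d\mu(e/d)$, we have
\begin{equation}\label{eq:typeone}
\tau_W^\flat(n)=\sum_{d\mid n}V_d(n),\qquad
V_d(n)=W\Big(d,\frac nd\Big)-\sum_{\substack{e\leq R\\ d\mid e}}
d\mu\Big(\frac ed\Big)\sum_{e\mid h}\frac{W(h,n/h)}h.
\end{equation}
Here $V_d=0$ unless $d\ll H_1$, and $V_d/\log(2R)$ is $Z$-smooth of size
$H_1H_2$. The next lemma is a form of the theorem of Selberg and Hooley on the
divisor function in progressions.

\begin{lemma}\label{lem:ap}
For all $K\geq1$ and $a\in\Z$ we have
\[
\sum_{n\equiv a\ (K)}\tau_W^\flat(n)\ll
Z^2K^\eps(a,K)\Big(\frac{H_1H_2}{KR}+\frac{H_1}{\sqrt K}+\sqrt K\Big)+ZR^2.
\]
\end{lemma}

\begin{proof}
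We apply Poisson summation to $\sum_{hk\equiv a\,(K)}W(h,k)$. Sorting by
$g=(h,K)$, we see that the complete sum at the frequency $(j_1,j_2)$ is
\[
\sum_{g\mid(a,j_2,K)}g\,S\Big(j_1,\frac{aj_2}{g^2};\frac Kg\Big)
\ll K^{1/2+\eps}(a,K)(j_2,K)^{1/2}.
\]
It is multiplied by
$K^{-2}\widehat W(j_1/K,j_2/K)\ll K^{-2}H_1H_2\prod_i(1+|j_i|H_i/KZ)^{-2}$.
So the terms with $j_2\neq0$ contribute
$O(Z^2K^\eps(a,K)(H_1/\sqrt K+\sqrt K))$. Since
$\sum_{e\mid g}\frakr_e(a)=g\one_{g\mid a}$, the terms with $j_2=0$ add up to
\begin{equation}\label{eq:zero}
\frac1K\sum_{e\mid K}\frakr_e(a)\sum_{e\mid h}\int W(h,k)\,dk.
\end{equation}
On the progression $a$ modulo $K$, the function $\frakr_e$ has mean value
$\frakr_e(a)\one_{e\mid K}$, with an error $O(e^2)$ in its partial sums. By
partial summation, the sum of $\tau_W^\sharp$ over the progression equals the
part $e\leq R$ of \eqref{eq:zero}, up to $O(ZR^2)$. The part $e>R$ is
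$O(\tau(K)(a,K)H_1H_2/KR)$.
\end{proof}

We fix $0<\eta\leq1/200$. Let $\calP$ be a set of primes in
$[N^\eta,N^{1/200}]$, and let $\nu(m)$ be the number of primes in $\calP$ that
divide $m$.

\begin{proposition}\label{prop:shift}
Let $Z\leq N^{1/10}$. Let $A,B,q,\frakn,a$ be integers with
$1\leq A,|B|,q\leq Z$ and $1\leq\frakn\leq N^2$. Assume that
$N^{1/2}/Z\leq x_1,x_2\leq N^{1/2}Z$ and $H_1H_2\leq NZ$. Let $W_0$ and $W$ be
$Z$-smooth of size $x_1$ and $(H_1,H_2)$, and put
\[
\alpha(m)=\mu(m)\nu(m)W_0(m)\one_{m\equiv a\,(q)}\one_{(m,\frakn)=1}.
\]
If $\gamma(m)\ll1$ is supported on $m\asymp x_2$, then uniformly for $t\in\Z$,
\[
\sum_{m_1,m_2}\alpha(m_1)\gamma(m_2)\,\tau_W\Big(\frac{Am_1m_2-t}B\Big)
\ll Z^{O(1)}N^{1-\eta/3}.
\]
The exponent of $Z$ is an absolute constant.
\end{proposition}

\begin{proof}
In this proof we suppress factors $Z^{O(1)}N^\eps$ in the symbols $\ll$ and $O$.
We may assume that $t\ll N$ and that $H_1\leq H_2$, so that $H_1\ll N^{1/2}$.

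Suppose first that $t=0$, so that $Am_1m_2=Bhk$ with $m_1$ squarefree. Put
$g=(m_1,B)$ and $h_1=(m_1/g,h)$. Then we can write uniquely
\[
m_1=gh_1k_1,\quad h=h_1h_2,\quad k=k_1k_2,\quad
(h_1k_1,B)=(k_1,h_2)=1,\quad Agm_2=Bh_2k_2.
\]
For each $m_2$ there are $O(1)$ triples $(g,h_2,k_2)$. We fix such a triple, the
prime counted by $\nu(m_1)$, and the smaller of $h_1$ and $k_1$. To the larger
one we apply Corollary \ref{cor:mob} and partial summation. The total is
\[
\ll x_2N^{1/200}\sum_{h\ll\sqrt{x_1}}(x_1/h)^{11/12}\ll N^{1-1/48+1/200},
\]
which is acceptable.

Now let $t\neq0$ and $R=N^\eta$. For the contribution of $\tau_W^\sharp$ we fix
$m_2$, $e$, $h$, the prime counted by $\nu(m_1)$, and the class of $m_1$ modulo
$e|B|$. Corollary \ref{cor:mob} and partial summation give the acceptable bound
$x_2x_1^{11/12}R^2N^{1/200}\ll N^{1-1/24+3/200}$.

It remains to treat $\tau_W^\flat$, which is $O(1)$ by \eqref{eq:typeone}. We
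write
\[
\mu(m_1)\nu(m_1)=-\sum_{\substack{pm'=m_1\\ p\in\calP,\ p\nmid m'}}\mu(m').
\]
At a cost of $O(N^{1-\eta})$ we drop the condition $p\nmid m'$ and discard the
$O(1)$ primes that divide $t$. We restrict $p$ to a dyadic interval $(P,2P]$ and
to a class modulo $q$, and separate the variables in $W_0(pm')$ by Mellin
inversion. With $s=m'm_2\asymp S=x_1x_2/P$, we have to bound sums
\[
\mathcal B=\sum_{s\asymp S}\Big|\sum_p\beta_p\,\tau_W^\flat(n_p(s))\Big|,
\qquad n_p(s)=\frac{Aps-t}B,\quad|\beta_p|\leq1.
\]
By Cauchy's inequality, with a smooth majorant $\psi$,
\begin{equation}\label{eq:cauchy}
\mathcal B^2\ll S\sum_{p_1,p_2}\Big|\sum_s\psi\Big(\frac sS\Big)
\overline{\tau_W^\flat(n_{p_1}(s))}\,\tau_W^\flat(n_{p_2}(s))\Big|.
\end{equation}
The terms with $p_1=p_2$ contribute $O(N^2/P)$.

Let $p_1\neq p_2$. We expand the first factor by \eqref{eq:typeone} and fix
$d\ll N^{1/2}$. The conditions on $s$ are then $Bd\mid Ap_1s-t$ and
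$B\mid Ap_2s-t$. If they are solvable, then $p_1\nmid Bd$, because
$p_1\nmid t$. The solutions thus form one class modulo a divisor of $|B|d$ that
is at least $|B|d/A$. Consequently $n=n_{p_2}(s)$ runs through a class $a'$
modulo $K$, where
\[
p_2d\leq K,\qquad K\mid Ap_2d.
\]
We have $p_2\nmid a'$, because $p_2\nmid t$. Moreover $(a',d)$ divides
$B(p_2n_{p_1}(s)-p_1n_{p_2}(s))=t(p_1-p_2)$, which is not zero. Therefore
$(a',K)\leq A\,(d,t(p_1-p_2))$.

Regard $\psi(s/S)\overline{V_d(n_{p_1}(s))}$ as a function $V(n)$. Both $s$ and
$n_{p_1}(s)$ are affine functions of $n$, with slopes $B/Ap_2$ and $p_1/p_2$.
Hence $W'(h,k)=W(h,k)V(hk)$ is $Z^4$-smooth up to a factor $\log(2R)$, and
$V\tau_W^\flat=\tau_{W'}^\flat$. Since $K\ll N^{1/2+1/200}$, we have
$H_1K^{1/2}+K^{3/2}+KR^2\ll N/R$. So Lemma \ref{lem:ap} bounds the sum over $s$
in \eqref{eq:cauchy} by
\[
\ll\frac N{PR}\sum_{d\ll N^{1/2}}\frac{(d,t(p_1-p_2))}d\ll\frac N{PR}.
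\]
We conclude that $\mathcal B^2\ll N^2(P^{-1}+R^{-1})\ll N^{2-\eta}$.
\end{proof}

\section{Moment estimates}
\label{sect:mom}

We fix $j\in\{0,1\}$ and the following parameters, in this order:
\begin{enumerate}
\item an absolute constant $C_0\geq2$, which is specified in the proof of
Proposition \ref{prop:off};
\item a number $0<\eta\leq1/1000$;
\item a number $\delta>0$ that is sufficiently small in terms of $\eta$;
\item a smooth function $Y\colon[0,\infty)\to[0,2]$ supported in
$[0,\frac12+\delta]$;
\item a large integer $P_0$.
\end{enumerate}
Then $N$ tends to infinity. We put
\[
X=N^{1/2+\delta},\qquad X_0=N^{1/2-C_0\delta},\qquad
\frakq=N\prod_{p\leq P_0}p,\qquad\calV=\frac{\varphi(\frakq)}\frakq\calL.
\]
Note that $\calV\to\infty$ and that $\sum_{p\mid\frakq}(\log p)/p\ll\log\calL$.
Let $\calP$ consist of all primes in $[N^\eta,N^{1/200}]$ that do not divide
$N$, and let
\[
\varrho=\sum_{p\in\calP}\frac1p=\log\frac1{200\eta}+o(1).
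\]
We define bounded sequences supported on $n\leq X$ by
\[
y_0(n)=\mu^2(n)\one_{(n,\frakq)=1}Y\Big(\frac{\log n}\calL\Big),\qquad
y(n)=\begin{cases}y_0(n),&\text{if }n\leq X_0,\\
y_0(n)\nu(n)/\varrho,&\text{if }n>X_0.\end{cases}
\]
Our mollifier is the product of
\[
E=\prod_{p\leq P_0}L_p(\tfrac12)^{-1}\qquad\text{and}\qquad
\calM=\sum_ny(n)\prod_{p\mid n}\Big(\frac2p-\frac{\lambda(p)}{\sqrt p}\Big).
\]
We have to evaluate the moments
\[
\calS_r=\E^h\big[\Phi\cdot(E\calM\Lambda^{(j)}(0))^r\big],\qquad r=1,2.
\]

With $\xi_e(m)=\mu(m)y(em)$, the Hecke relations give
\begin{equation}\label{eq:expand}
\begin{aligned}
\calM&=\sum_k\frac{\tau(k)}k\sum_{m}\xi_k(m)\frac{\lambda(m)}{\sqrt m},\\
\calM^2&=\sum_{d,k_1,k_2}\frac{\tau(k_1)\tau(k_2)}{dk_1k_2}\sum_{m_1,m_2}
\xi_{dk_1}(m_1)\xi_{dk_2}(m_2)\frac{\lambda(m_1m_2)}{\sqrt{m_1m_2}}.
\end{aligned}
\end{equation}
The outer sums have total mass $O(\calL^5)$. In error terms we may therefore fix
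$k,d,k_1,k_2$, and we then write $\xi$ and $\xi'$ for the two sequences. If
$m>X_0$ and $\xi_e(m)\neq0$, then $e$ is squarefree and coprime to $\frakq$, and
$e\leq X/X_0<N^\eta$. For such $e$ we have
\begin{equation}\label{eq:long}
\xi_e(m)=\varrho^{-1}\mu(m)\nu(m)\one_{(m,e\frakq)=1}
Y\Big(\frac{\log em}\calL\Big)\qquad(m>X_0).
\end{equation}
This is the shape required in Proposition \ref{prop:shift}.

We write $A\lesssim B$ if $A\ll N^{c\delta}B$ with an \emph{absolute} constant
$c$. The constant implied in $\ll$ may depend on all the fixed parameters.

\subsection{The off-diagonal terms}
For arguments of real part greater than $1/2$ we put
\[
F_1(s)=\E[\Phi E\calM\Lambda(s)],\qquad
F_2(s_1,s_2)=\E[\Phi E^2\calM^2\Lambda(s_1)\Lambda(s_2)].
\]

\begin{proposition}\label{prop:off}
Up to errors $O(N^{-\delta/2})$, we have
\[
\calS_1=\frac1{2\pi i}\int_{(1)}F_1^{(j)}(s)N^{3s/5}\frac{ds}s,\qquad
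\calS_2=\frac1{\pi i}\int_{(1)}(\partial_1^j\partial_2^jF_2)(s,s)\frac{ds}s.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Approximate functional equations.} For $f\in\calH(N)$ the
functional equation gives, whatever its sign,
\begin{equation}\label{eq:afe}
\Lambda^{(j)}(0)=\frac1{2\pi i}\int_{(1)}\Lambda^{(j)}(s)N^{3s/5}\frac{ds}s
+O(N^{-10}),\qquad
\Lambda^{(j)}(0)^2=\frac1{\pi i}\int_{(1)}\Lambda^{(j)}(s)^2\frac{ds}s.
\end{equation}
We have $L(s_1,f)L(s_2,f)=\zeta^{(N)}(s_1+s_2)\sum\lambda_f(ab)a^{-s_1}b^{-s_2}$.
So the two integrals are equal to
\[
\sum_a\frac{\lambda_f(a)}{\sqrt a}U_1(a)\qquad\text{and}\qquad
\sum_{a,b}\frac{\lambda_f(ab)}{\sqrt{ab}}U_2(a,b).
\]
Moving the contour to the right shows that the terms with $a>N^{11/10+\delta}$,
respectively $ab>N^{1+\delta}$, are negligible. Moving it to $\Re s=1/\calL$
shows that the remaining pieces of $U_r$ in a smooth dyadic partition are
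$1$-smooth up to a factor $N^\eps$.

The polynomial $\Phi E^r$ is a combination, with bounded coefficients, of
products $\lambda(u_0)\lambda(w_0)$. Here $u_0$ and $w_0$ are bounded and
composed of primes $p\leq P_0$, with $(u_0,N)=1$ and $w_0\mid N^\infty$. Using
\eqref{eq:expand}, we apply Proposition \ref{prop:new} to the pairs
$(u_0m,w_0a)$ and $(u_0m_1m_2,w_0ab)$. The diagonal terms give the asserted
integrals.

\emph{Step 2: Large $D\ell$.} Consider the contribution of a quadruple
$(D,\ell,v_1,v_2)$ in \eqref{eq:new}, and put $M=N/D$. By Lemma \ref{lem:iso}
(i) it is a sum over the newforms $f$ with $N_f\mid M$, in which the sums over
$m$ or $m_1,m_2$ reassemble to $\calM^r$. The sums over $a$ or $a,b$ give the
integrals \eqref{eq:afe}, with $L(\frac12+s,f)$ or
$L(\frac12+s_1,f)L(\frac12+s_2,f)$ modified at the primes dividing $N$. The
modifying factor is holomorphic and $O(N^\eps)$ when $s,s_1,s_2$ have
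non-negative real parts. We move the contour to $\Re s=2/\calL$ and express the
derivatives by Cauchy's formula on circles of radius $1/\calL$. By Lemma
\ref{lem:triv} the contribution is
\[
\ll N^\eps\frac{\tau(\ell^2)}{D\ell}\Big(1+\frac X{\sqrt M}\Big)
\ll N^{\delta+\eps}(D\ell)^{-1/2}\ell^{-1/4}.
\]
Its diagonal part is trivially $O(N^\eps/D\ell)$. Since
$\sum_{\ell\mid N^\infty}\ell^{-1/4}\ll N^\eps$, the off-diagonal terms with
$D\ell>N^{4\delta}$ contribute $O(N^{\eps-\delta})$.

From now on let $D\ell\leq N^{4\delta}$, so that $M\gtrsim N$. We resolve the
condition $v_1v_2\mid n$, using
$\one_{p\mid ab}=\one_{p\mid a}+\one_{p\mid b}-\one_{p\mid a}\one_{p\mid b}$,
and rescale $a$ and $b$. This leaves $\lesssim1$ sums in which $a$ and $b$ are
unrestricted. Their Kloosterman sums are $S(um,wa;c)$ and $S(um_1m_2,wab;c)$,
where $M\mid c$ and $u,w\lesssim1$ are fixed positive integers.

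\emph{Step 3: The first moment.} The terms with $c>N^{10}$ are negligible by
Weil's bound. Put $g=(w,c)$ and $c'=c/g>1$. If $U$ is $1$-smooth of size $x$,
opening the Kloosterman sum gives
\[
\sum_aU(a)S(um,wa;c)\ll g\sum_{k\geq1}x(1+xk/c')^{-2}\ll c.
\]
The argument $z$ of the Bessel function is at most $1$, and $J_1(z)/z$ is
smooth. So the off-diagonal terms of $\calS_1$ are
$\lesssim X\sum_{M\mid c,\,c\leq N^{10}}c^{-1}\lesssim N^{-1/2}$.

\emph{Step 4: Localization of the second moment.} After smooth dyadic partitions
we have to bound blocks
\[
\mathcal O=\sum_{M\mid c}\frac{\psi(c/C)}c\sum_{m_1,m_2,a,b}
\frac{\xi(m_1)\xi'(m_2)U(a,b)}{\sqrt{m_1m_2ab}}S(um_1m_2,wab;c)
J_1\Big(\frac{4\pi\sqrt{uwm_1m_2ab}}c\Big).
\]
Here $\xi$ and $\xi'$ include cutoffs of sizes $x_1,x_2\lesssim N^{1/2}$, the
function $U$ is $1$-smooth of size $(x_3,x_4)$ with $x_3x_4\lesssim N$, and
$C\gtrsim N$. Once $C^2$ exceeds a constant multiple of $uwx_1x_2x_3x_4$, the
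inequality \eqref{eq:ls2} gives
\[
\mathcal O\lesssim C^\eps(x_1x_2x_3x_4/C^2)^{1/4}.
\]
So, for a large absolute constant $C_1$, the blocks with
$x_1x_2x_3x_4\leq C^2N^{-C_1\delta}$ contribute $O(N^{-\delta})$ to $\calS_2$.
In all other blocks we have
\begin{equation}\label{eq:range}
x_1,x_2\gtrsim N^{1/2},\qquad x_3x_4\gtrsim N,\qquad C\lesssim N.
\end{equation}
Up to this point we have used only that $y$ is bounded and is supported on
squarefree $n\leq X$ coprime to $\frakq$. Hence the exponents implicit in
\eqref{eq:range} do not depend on $C_0$. We choose $C_0$ so large that
\eqref{eq:range} forces $m_1,m_2>X_0$. Then \eqref{eq:long} applies.

\emph{Step 5: The remaining blocks.} There are $\lesssim1$ values of $c$, and
the argument $z$ of the Bessel function is $\lesssim1$. We separate the
variables in $J_1(z)/z$ by Mellin inversion. This twists $\xi,\xi',U$ by
imaginary powers with exponents $\lesssim1$, up to a negligible error. So it
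suffices to bound
\[
\mathcal O'=N^{-2}\sum_{m_1,m_2}\xi(m_1)\xi'(m_2)
\sum_{a,b}U(a,b)S(m,wab;c),\qquad m=um_1m_2,
\]
where $c$ is fixed and all weights are $Z$-smooth with $Z\lesssim1$. Write
$g=(w,c)$, $w=gw'$ and $c=gc'$, and let $\overline{w'}$ be an inverse of $w'$
modulo $c'$. For $(x,c)=1$, the sum of $e^{2\pi i(xwab+ah+bk)/c}$ over $a,b$
modulo $c$ vanishes unless $h=gh'$ and $k=gk'$. In that case it equals
$cg\,e^{-2\pi i\bar x\overline{w'}h'k'/c'}$. Poisson summation therefore gives
\[
\sum_{a,b}U(a,b)S(m,wab;c)=\frac1{c'}\sum_{h,k\in\Z}
\widehat U\Big(\frac h{c'},\frac k{c'}\Big)\frakr_c(m-g\overline{w'}hk).
\]
We have $\sum_k\widehat U(0,k/c')=c'\sum_{c'\mid b}\int U(a,b)\,da\ll x_3x_4$,
and likewise with the variables interchanged. So the terms with $hk=0$
contribute $\lesssim N^{-2}\sum_{m_1,m_2}(m,c)\lesssim N^{-1}$ to $\mathcal O'$.

For $hk\neq0$ we fix the signs and localize smoothly to $|h|\asymp H_1$ and
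$|k|\asymp H_2$. By \eqref{eq:range} we may assume that
$H_1H_2\lesssim N^2/x_3x_4\lesssim N$. The localized $\widehat U$ is $x_3x_4$
times a $Z$-smooth function. We also fix the classes of $m_1$ and $m_2$ modulo
$g$, and the value of
\[
t=w'um_1m_2-ghk\lesssim N.
\]
Since $m-g\overline{w'}hk=(1-w'\overline{w'})m+\overline{w'}t$ and
$c'\mid1-w'\overline{w'}$, this fixes the Ramanujan sum, and bounds it by
$g\,(c,t)$. What is left is the sum of Proposition \ref{prop:shift}, with
$A=w'u$, $B=\pm g$, $q=g$ and some $Z\lesssim1$. Hence
\[
\mathcal O'\lesssim N^{-1}+N^{-3}x_3x_4\,N^{1-\eta/3}\sum_{|t|\lesssim N}(c,t)
\lesssim N^{-\eta/3}.
\]
Since $\delta$ is small in terms of $\eta$, this proves the proposition.
\end{proof}

\subsection{The main terms}
Let $p\nmid N$ and $t_i=p^{-1/2-s_i}$. The $\lambda(p^k)$ are orthonormal for
the Sato--Tate measure. Therefore $\E[\lambda(p^k)L_p(\frac12+s_1)]=t_1^k$ and
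\[
\E[\lambda(p^k)L_p(\tfrac12+s_1)L_p(\tfrac12+s_2)]
=\frac1{1-t_1t_2}\sum_{a+b=k}t_1^at_2^b.
\]
By independence it follows that
\begin{equation}\label{eq:factor}
\begin{aligned}
F_1(s)&=Q^s\Gamma(1+s)B_1(s)G_1(s),\\
F_2(s_1,s_2)&=Q^{s_1+s_2}\Gamma(1+s_1)\Gamma(1+s_2)
\zeta^{(\frakq)}(1+s_1+s_2)B_2(s_1,s_2)G_2(s_1,s_2).
\end{aligned}
\end{equation}
Here $G_1$ and $G_2$ arise from the expansions \eqref{eq:expand} of $\calM$ and
$\calM^2$ by the substitutions
\begin{equation}\label{eq:subst}
\lambda(m)\mapsto m^{-1/2-s}\qquad\text{and}\qquad
\lambda(m)\mapsto\sum_{hk=m}h^{-1/2-s_1}k^{-1/2-s_2},
\end{equation}
and
\[
B_r=\E\Big[\Phi E^r\prod_{i=1}^r\prod_{p\mid\frakq}L_p(\tfrac12+s_i)\Big].
\]
The $B_r$ are holomorphic and $O(N^\eps)$ for $\Re s_i\geq-1/3$.

\begin{lemma}\label{lem:res}
We have
\[
\calS_1=F_1^{(j)}(0)+o(1),\qquad
\calS_2=2\Res_{s=0}s^{-1}(\partial_1^j\partial_2^jF_2)(s,s)+o(1).
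\]
\end{lemma}

\begin{proof}
We move the contours in Proposition \ref{prop:off} to $\Re s=-1/4$. The only
pole is at $s=0$. The first integral becomes
$O(N^\eps(X/QN^{3/5})^{1/4})$. In the second we may assume that
$|\Im s|\leq\calL^2$. We split $G_2$ into smooth dyadic blocks in
$m_1,m_2,h,k$. The blocks that meet the range $\min(m_1,m_2)\leq X_0$ contribute
$O(N^\eps(X_0X/N)^{1/4})$, which is $o(1)$ as $C_0\geq2$. To the others we apply
\eqref{eq:long} and Proposition \ref{prop:shift} with $t=0$ and $A=B=q=1$. They
contribute $\lesssim N^{-\eta/3}$.
\end{proof}

For the rest of this section the implied constants are absolute, and $N$ is
large in terms of all the parameters. We put
\[
\epsilon=\delta\varrho^{-1/2}+P_0^{-1},\qquad Y_0=Y,\qquad
Y_{i+1}(u)=\int_u^\infty Y_i(v)\,dv.
\]

\begin{lemma}\label{lem:G}
We have $G_1(0)=\calV\,(Y_1(0)+O(\epsilon))$ and
$G_1'(0)=\calV\calL\,(Y_2(0)+O(\epsilon))$. For $s_i=\sigma_i/\calL$ with
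complex $|\sigma_i|\leq1/4$ we have
\[
G_2(s_1,s_2)=\calV\Big(\int_0^\infty
\big(Y+(\sigma_1+\sigma_2)Y_1+\sigma_1\sigma_2Y_2\big)^2du+O(\epsilon)\Big).
\]
\end{lemma}

\begin{proof}
Write $\langle F\rangle=\calV^{-1}\sum_{n\leq X,\,(n,\frakq)=1}F(n)/n$ and
$u_n=(\log n)/\calL$. M\"obius inversion gives
\begin{equation}\label{eq:harm}
\sum_{n\leq x,\ (n,\frakq)=1}\frac1n=\frac{\varphi(\frakq)}\frakq
(\log x+c_\frakq)+O\Big(\frac{\tau(\frakq)}x\Big),\qquad c_\frakq\ll\log\calL.
\end{equation}
So the distribution of $u_n$ under $\langle\cdot\rangle$ converges to Lebesgue
measure on $[0,\frac12+\delta]$. Also $\langle\one_{d\mid n}\rangle\ll1/d$, and
therefore
\begin{equation}\label{eq:sq}
\Big\langle1-\mu^2(n)+\sum_{p\mid n}\frac1p\Big\rangle
\ll\sum_{p>P_0}p^{-2}\ll P_0^{-1}.
\end{equation}
If $d$ is a product of at most two primes in $\calP$, then \eqref{eq:harm} gives
$\langle\one_{n>X_0}\one_{d\mid n}\rangle=(C_0+1)\delta/d+O(N^{-1/3})$.
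Expanding the square, we obtain
$\langle\one_{n>X_0}(\nu/\varrho-1)^2\rangle\ll\delta/\varrho$. Hence $z=y-y_0$,
which is supported on $n>X_0$, satisfies
\begin{equation}\label{eq:tk}
\langle z^2\rangle\ll\delta\varrho^{-1},\qquad
\langle|z|\rangle\ll\delta\varrho^{-1/2}.
\end{equation}
Since $G_1(s)=\sum_ny(n)n^{-1}\prod_{p\mid n}(2-p^{-s})$ and
$Y_2(0)=\int uY(u)\,du$, the assertions on $G_1$ follow.

The second substitution in \eqref{eq:subst} is a product of linear functionals,
one for each prime. Under the functional at $p$, the variable $\lambda(p)$ has
mean $t_1+t_2$ and variance $1-t_1t_2$. Let $\kappa$ be the multiplicative
function supported on squarefree integers with
$\kappa(p)=2-p^{-s_1}-p^{-s_2}$. Expanding $\calM$ in centered variables, we get
\[
G_2=\calV\Big\langle(Ty)(n)^2\prod_{p\mid n}(1-p^{-1-s_1-s_2})\Big\rangle,
\qquad(Ty)(n)=\sum_k\frac{\kappa(k)}ky(nk).
\]
The product over $p\mid n$ has modulus at most $1$ and equals
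$1+O(\sum_{p\mid n}1/p)$. We have
$\kappa(p)\ll p^{1/(4\calL)}(\log p)/\calL$. Hence
$\sum_{k\leq X}|\kappa(k)|/k\ll1$, and $\sum_{k\mid n}|\kappa(k)|\ll1$ for
$n\leq X$. So $T$ is bounded on $L^\infty$ and $L^1$ of $\langle\cdot\rangle$,
and therefore on $L^2$. As $(Ty)^2=(Ty_0)^2+2\,Ty_0\,Tz+(Tz)^2$ and
$|y_0|\leq2$, the estimates \eqref{eq:sq} and \eqref{eq:tk} show that
$G_2=\calV(\langle(Ty_0)^2\rangle+O(\epsilon))$.

To compute $Ty_0$, we write $Y(u)=\int\phi(\xi)e^{-vu}d\xi$ for $u\geq0$, where
$v=1+i\xi$ and $\phi$ is a Schwartz function. For squarefree $n\leq X$ coprime
to $\frakq$,
\[
(Ty_0)(n)=\int\phi(\xi)e^{-vu_n}
\prod_{p\nmid n\frakq}\big(1+\kappa(p)p^{-1-v/\calL}\big)\,d\xi.
\]
The numbers $|\kappa(p)|p^{-1-1/\calL}$ have a bounded sum. The sum of their
squares is $o(1)$, and so is their sum over $p\mid n\frakq$. Moreover,
$\sum_pp^{-1-s}+\log s$ has a limit as $s\to0$. So the product is bounded, and
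for fixed $\xi$ it tends to $(v+\sigma_1)(v+\sigma_2)/v^2$, uniformly in $n$ and
$\sigma_i$. By dominated convergence,
\[
(Ty_0)(n)=\big(Y+(\sigma_1+\sigma_2)Y_1+\sigma_1\sigma_2Y_2\big)(u_n)+o(1).
\]
Together with \eqref{eq:harm} and \eqref{eq:sq} this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:main}
With $I=\int_0^\infty(\frac12+u)^jY(u)\,du$ we have
\[
\calS_1=\calV\calL^j\,(I+O(\epsilon)),\qquad
\calS_2=\calV^2\calL^{2j}\Big(12^{-j}\int_0^\infty Y^2du+2I^2+O(\epsilon)\Big).
\]
\end{proposition}

\begin{proof}
Let $s_i=\sigma_i/\calL$ with $|\sigma_i|\leq1/4$. In $B_r$, the factor $E^r$
cancels the Euler factors at $p\leq P_0$ up to $1+o(1)$, and each prime
$p\mid N$ with $p>P_0$ contributes $1+O(p^{-2})$. Hence $B_r=1+O(P_0^{-1})$.
Since $Q^{s_1}\Gamma(1+s_1)=e^{\sigma_1/2}+o(1)$, the formula for $\calS_1$
follows from \eqref{eq:factor} and Lemmas \ref{lem:res} and \ref{lem:G}. Note
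that $I=Y_1(0)$ if $j=0$, and $I=\frac12Y_1(0)+Y_2(0)$ if $j=1$.

Put $w=\sigma_1+\sigma_2$. We have
$w\,\zeta^{(\frakq)}(1+w/\calL)=\calV(1+o(1))$. So the holomorphic function
$wF_2/\calV^2$ of $\sigma_1,\sigma_2$ differs by $O(\epsilon)$ from
$w\mathcal F$, where
\[
\mathcal F=\frac{e^{w/2}}w\int_0^\infty(Y+wY_1+\sigma_1\sigma_2Y_2)^2du
=A(w)+\sigma_1\sigma_2B(w)+(\sigma_1\sigma_2)^2C(w).
\]
We compute the residue in Lemma \ref{lem:res} on the circle $|s|=1/(8\calL)$. By
Cauchy's estimates, $\calS_2/\calV^2\calL^{2j}$ is, up to $O(\epsilon)$, twice
the constant term of $(\partial_1^j\partial_2^j\mathcal F)(\sigma,\sigma)$. Let
$a_k$ and $b_k$ be the Laurent coefficients of $A$ and $B$. The functions
$A,B,C$ have at most simple poles, so this constant term is $a_0$ for $j=0$ and
$2a_2+b_0$ for $j=1$.

Write $I_{kl}=\int_0^\infty Y_kY_l\,du$. Since $Y_{i+1}'=-Y_i$, we have
\[
2I_{01}=Y_1(0)^2,\qquad I_{11}+I_{02}=Y_1(0)Y_2(0),\qquad2I_{12}=Y_2(0)^2.
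\]
Therefore
\begin{align*}
2a_0&=I_{00}+4I_{01}=I_{00}+2Y_1(0)^2,\\
4a_2+2b_0&=\tfrac1{12}I_{00}+I_{01}+2(I_{11}+I_{02})+4I_{12}
=\tfrac1{12}I_{00}+2\big(\tfrac12Y_1(0)+Y_2(0)\big)^2.\qedhere
\end{align*}
\end{proof}

\section{Analytic ranks}
\label{sect:rank}

We now combine the two moments.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ such that, for $j\in\{0,1\}$ and all
sufficiently large integers $N$,
\[
\frac{|\{f\in\calH(N);\ r(f)=j\}|}{|\calH(N)|}
\geq\frac12\big(1-2^{-2j-1}\big)+\delta_0.
\]
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the set in question. Since $\Phi>0$, Cauchy's inequality
gives $\calS_1^2\leq\calS_2\,\E^h[\Phi\one_{\mathcal G}]$. Assume that
$I\geq1/4$. By Proposition \ref{prop:main} and Lemma \ref{lem:weights}, there is
an absolute constant $C_2$ such that, for large $N$,
\begin{equation}\label{eq:final}
\frac{|\mathcal G|}{|\calH(N)|}\geq\frac{I^2}{12^{-j}\int Y^2+2I^2}
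-C_2\big(\delta\varrho^{-1/2}+P_0^{-1/2}\big).
\end{equation}
For the function $Y=(\frac12+u)^j\one_{[0,1/2+\delta]}$ we have
$I=\int Y^2>1/4$, and the fraction equals
\[
\tfrac12\big(1-(2+2\delta)^{-2j-1}\big)\geq\tfrac12\big(1-2^{-2j-1}\big)
+\delta/6\qquad(\delta\leq1/18).
\]
We first choose $\eta$ so small that $C_2\varrho^{-1/2}\leq1/24$. Next we fix an
admissible $\delta$. We then take a smooth $Y$ for which the fraction is within
$\delta/24$ of the above value. Finally we take $P_0$ so large that
$C_2P_0^{-1/2}\leq\delta/24$. The theorem follows with $\delta_0=\delta/24$.
\end{proof}

\begin{remark}\label{rem:without}
If $Y$ is supported in $[0,\frac12-C_0\delta]$, then $y$ vanishes beyond $X_0$.
Proposition \ref{prop:shift} is then never invoked, and \eqref{eq:final} does
not depend on Theorem \ref{thm:qrh}. Letting $\delta$ tend to zero, we obtain
the proportions $1/4-o(1)$ and $7/16-o(1)$ for arbitrary level without the
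zero-free half-plane.
\end{remark}

\subsection{Applications to modular and Shimura curves}
Let $D$ be a product of an even number of distinct primes, and let $N$ be
coprime to $D$. We write $J_0^D(N)$ for the Jacobian of the Shimura curve of
discriminant $D$ and Eichler level $N$. For $D=1$ this is $J_0(N)$.

\begin{corollary}\label{cor:jac}
Let $g=\dim J_0^D(N)$. If $DN$ is sufficiently large, then
\[
\rank J_0^D(N)(\Q)\geq\Big(\frac7{16}+\frac{\delta_0}2\Big)g,
\]
and $J_0^D(N)$ has a quotient over $\Q$ of dimension at least
$(\frac14+\frac{\delta_0}2)g$ whose Mordell--Weil group is finite.
\end{corollary}

\begin{proof}
Let $A_f$ be the abelian variety attached to the Galois orbit of a newform $f$.
Its dimension is the size of the orbit. By the Jacquet--Langlands correspondence
and Faltings' isogeny theorem, $J_0^D(N)$ is isogenous over $\Q$ to the product
of the $A_f^{\tau(N/M)}$, taken over $M\mid N$ and the orbits in $\calH(DM)$.
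If $r(f)\leq1$, then all conjugates of $f$ have the same analytic rank and
$\rank A_f(\Q)=r(f)\dim A_f$; see \cite{GZ} and \cite{KL}, and \cite{BFH} and
\cite{Wa} for the auxiliary quadratic twists. We apply Theorem \ref{thm:main} to
each level $DM$. The levels that are too small for the theorem contribute
$O(\tau(N))$ to the dimension. This is $o(g)$, because
$g\geq|\calH(DN)|\gg\varphi(DN)$.
\end{proof}

\end{document}
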